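\documentclass[10pt,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Fq}{\mathbf{F}_q}
\newcommand{\Fbar}{\overline{\mathbf{F}}_p}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\Kfin}{K^{\mathrm{fin}}}
\DeclareMathOperator{\Stab}{Stab}

\begin{document}
\title{The Tate--Voloch Conjecture in Positive Characteristic}
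\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Tate--Voloch conjecture over every non-Archimedean field of positive characteristic: the torsion points of a semiabelian variety which do not lie on a given subvariety are bounded away from it. No condition is imposed on the order of the points, the field of definition, the reduction or the residue field. The statement was known for points of order prime to the characteristic on abelian varieties over local fields. We also obtain a version for subgroups of finite rank.

The proof treats high powers of the Frobenius as infinitely contracting automorphisms of an ultrapower. They split the division points of a formal group into pieces with incomparable valuations, and algebraic functions can detect only finitely many of the pieces.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection{Motivation and Background}
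Let $K$ be a field with a non-Archimedean absolute value, $A$ a semiabelian variety over $K$ and $X\subseteq A$ a closed subvariety. Embed $A$ as a locally closed subvariety of a projective space, and let $f_1,\ldots,f_r$ be forms defining the closure of $X$. For $x\in A(K)$, written in homogeneous coordinates of maximum norm $1$, put
\[
d(x,X)=\max_i|f_i(x)|.
\]
The Manin--Mumford conjecture concerns the torsion points with $d(x,X)=0$. The following conjecture says that no others come close.

\begin{conj}\label{conj}
There is $c>0$ such that every torsion point $x\in A(K)$ either lies on $X$ or satisfies $d(x,X)\geq c$.
\end{conj}

Tate and Voloch \cite{TV} stated this for $K=\mathbf{C}_p$ and proved it for tori. The formulation over a general field is Conjecture 4.1 of Voloch's survey \cite{Vo}. Over function fields, bounds of this kind are the local input to recent work on integral torsion points and on logarithmic equidistribution \cite{JLS,JLS2}.

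\subsection{Main Results}
We settle the conjecture in positive characteristic.

\begin{thm}\label{main}
Conjecture \ref{conj} holds for every non-Archimedean field $K$ of characteristic $p>0$.
\end{thm}

The field may be algebraically closed, so all torsion points are covered. Our constant $c$ is not effective.

The method also applies to subgroups $\Gamma$ of \emph{finite rank}, meaning that $\Gamma\otimes\QQ$ has finite dimension. Such a group need not be discrete, and its closure need not be locally compact, since it may contain all $p$-power division points of its elements.

\begin{thm}\label{finite-rank}
Let $K$ be complete and algebraically closed of characteristic $p$, and let $k\subseteq K$ be a field of representatives for the residue field. Let $A$ be an abelian variety over $K$ which receives no nonzero homomorphism from an abelian variety defined over $k$. Let $\Gamma\subseteq A(K)$ have finite rank and let $X\subseteq A$ be a closed subvariety.
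\begin{enumerate}
\item If $x_n\in\Gamma$ and $d(x_n,X)\to0$, then $X$ contains a coset $a+B$ of an abelian subvariety such that a subsequence of $(x_n)$ converges to $a$ in $A/B$.
\item If $X$ contains no coset of positive dimension, then $X(K)$ meets the closure of $\Gamma$ in a compact set.
\end{enumerate}
\end{thm}

We now place these statements in context.

\textbf{Previous Work.} Scanlon \cite{Sc1,Sc2} proved the conjecture over $\mathbf{C}_p$ for $A$ defined over $\overline{\QQ}_p$, after partial results of Buium \cite{Bu} and Voloch. Corpet \cite{Co} gave a geometric proof when $X$ is defined over $\overline{\QQ}_p$ too. In characteristic $p$, Hrushovski \cite[\S6]{Hr} obtained approximation results for finitely generated groups in abelian varieties with no isotrivial part. The result closest to Theorem \ref{main} is due to de Jong, Looper and Shokrieh \cite[Theorem 7.8]{JLS}. Adapting Corpet's method, they treat points of order prime to $p$ on abelian varieties over completions of global function fields.

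\textbf{The Obstacles in Characteristic $p$.} The method of Scanlon and Corpet moves torsion points by isometries of $K$ which fix $A$. This is not available here, for two reasons. Points of $p$-power order can be purely inseparable over the field of definition, as on a Tate curve, and then no automorphism moves them. Also, a finitely generated field of definition can be dense in $K$, and then there is no nontrivial isometry to use. A further difficulty is that over a general residue field the reduction of $A$ has no Frobenius endomorphism.

\textbf{The Work of Dor and Hrushovski.} Our starting point is the principle of \cite{DH} that a nonstandard power $\sigma$ of the Frobenius is an \emph{$\omega$-increasing} automorphism of a valued field: $n\alpha<\sigma\alpha$ for all positive values $\alpha$ and all $n$. Terms involving different powers of $\sigma$ then lie at incomparable scales, and this forces finiteness properties on valuations. We apply the principle to all nonstandard Frobenius powers at once. From \cite{DH} we also take the passage to an Archimedean quotient of an ultrapower, where approximation questions become questions about the residue field. Their model completeness theorem is not needed.

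\textbf{Other Sources.} The lifting map of Section \ref{sec:lift} comes from Drinfeld's rigidity argument \cite{Ka}, in the universal cover form of \cite{SW}. Xie \cite{Xie} and Qiu \cite{Qiu} used such covers for $p$-adic problems of Tate--Voloch type, and R\"ossler \cite{Ro} used lifts to infinitely $p$-divisible points for the Mordell--Lang conjecture. Our sums of Frobenius translates are a valuative counterpart of the $F$-sets of Moosa and Scanlon \cite{MS}; see also \cite{GM}. Descending the formal group, when the variety itself does not descend, is an idea found in Ziegler's work \cite{Zi}.

\begin{rem}
Theorem \ref{main} fails for analytic subvarieties of an affinoid in $A$. Let $v(t)=1$ and let $A$ be the product of the Tate curves with periods $t$ and $t(1+t)$. For $r=p^j/(p^{j+1}+1)$ the point $(t^r,t^r(1+t)^r)$ is torsion, and lies in the affinoid $0\leq v(z_1),v(z_2)\leq\frac12$. The function $z_2/z_1-1$ has valuation $p^j$ there.
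\end{rem}

\subsection{Separation of Scales}
The mechanism of the proof can be seen in a torus.

\begin{example}
Let $p\neq2$ and $v(t)=1$. Consider the point $(z_1,z_2)=y^\alpha$, where $y=(1+t,1-t)$ and $\alpha$ is a nonstandard element of $\ZZ[1/p]$. Let $m$ be negative and infinite.

If $\alpha=p^m$, the point is generic on the line $z_1+z_2=2$, and the field $\mathbf{F}_p(z_1,z_2)$ has only infinitesimal values. If $\alpha=p^m+p^{m'}$ with $m'-m$ positive and infinite, then $z_1+z_2-2=2t^{p^m+p^{m'}}$. A second value $p^{m'}$ has appeared, and the point is now generic in the plane. From here on, terms added to $\alpha$ at still higher scales change the valuation of no polynomial over $\mathbf{F}_p$.

So at most two scales are visible, however many digits $\alpha$ has. If one of them is the real scale, say $m'=0$, we can remove that term by dividing by the standard point $y$.
\end{example}

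Theorem \ref{separation} establishes this behavior in any semiabelian variety over the residue field. After translation by a standard point, a nonstandard division point generates a field whose values are all infinitesimal or infinite. In the Archimedean quotient of the ultrapower such a field becomes trivially valued.

We apply this to the reduction of $A$. It follows that the locus of a limit of torsion points is, up to translation, the Zariski closure of a set of points lifted canonically from the special fiber. Those points are infinitely $p$-divisible over a Noetherian ring, and Hrushovski's work on the Mordell--Lang conjecture describes their closure.

\subsection{Prerequisites}
Apart from standard algebraic geometry and \L o\'s's theorem, we use three results: the Dieudonn\'e--Manin classification (Fact \ref{DM}), semistable reduction with Raynaud's uniformization (Fact \ref{uniformization}), and Hrushovski's theorem (Fact \ref{hrushovski}).

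\subsection{Organization of the Paper}
In Section \ref{sec:scales} we attach a subfield of the ultrapower to each scale. In Section \ref{sec:formal} we equip the formal group of a semiabelian variety with a Frobenius. In Section \ref{sec:separation} we prove the separation theorem. In Section \ref{sec:lift} we transport it from the special fiber to $A$. In Section \ref{sec:proof} we deduce the main theorems.

\subsection{Conventions and Notation}

\subsubsection{} From now on $K$ is algebraically closed of characteristic $p$, and complete for a valuation $v$ with value group $\RR$. Every non-Archimedean field of characteristic $p$ embeds in such a field, with an algebraic extension of residue fields. We write $\cO$ for the valuation ring and $\cM$ for its maximal ideal. We fix a field of representatives $k\subseteq\cO$, and a homomorphism $r\mapsto t^r$ from $\RR$ to $K^\times$ with $v(t^r)=r$. For $\gamma\in\RR^d$ this gives a point $t^\gamma\in\Gm^d(K)$.

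\subsubsection{} Group laws are written additively. The \emph{locus} of a point over a field is the smallest closed subvariety over that field which contains it. For a subvariety $Y$ of a semiabelian variety, $\Stab(Y)$ is the reduced identity component of its stabilizer. Recall that a semiabelian variety over an algebraically closed field acquires no new semiabelian subvarieties over a larger field.

\subsubsection{} We fix a nonprincipal ultrafilter on $\mathbf{N}$, to which ``almost all'' refers. A star denotes the ultrapower, and functions are extended to ultrapowers termwise. Thus $K^*$ has value group $\RR^*$ and field of representatives $k^*$.

Let $\Kfin\subseteq K^*$ consist of the elements whose valuation is bounded below by a real number. This is a valuation ring containing $K$. Its maximal ideal consists of the \emph{negligible} elements, whose valuation exceeds every real number. Its residue field $\Omega$ is an algebraically closed extension of $K$, complete for the real valuation given by the standard part of $v$. We write $\cO_\Omega$ for the valuation ring of $\Omega$.

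Suppose that a sequence of $K$-points $x_n$ of a variety defines a $\Kfin$-point. We denote the resulting $\Omega$-point by $\lim x_n$. Limits commute with morphisms of varieties, and with analytic maps defined on an affinoid containing the $x_n$. The limit is $K$-rational exactly when the sequence converges along the ultrafilter in the valuation topology.

\section{Scales}\label{sec:scales}

In this section we construct subfields of $K^*$ whose values lie in a single Archimedean class. We fix a power $q$ of $p$ and a subfield $k_1\subseteq k$ with $k_1\cap\Fbar=\Fq$. They will be chosen in Proposition \ref{charts}.

For $m\in\ZZ^*$ let $\sigma_m$ be the automorphism $a\mapsto a^{q^m}$ of $K^*$. It preserves $k^*$ and $\Fbar$, and multiplies valuations by $q^m$. For $m$ positive and infinite it is $\omega$-increasing.

\begin{defn}
A \emph{scale} is an element of the ordered group $\ZZ^*/\ZZ$. The scale of a positive $\rho\in\RR^*$ is the class of the $m$ with $q^m\leq\rho<q^{m+1}$. If $s$ is the class of $m$, we put $\Delta_s=\RR q^m$. For a set $S$ of scales we put $\Delta_S=\sum_{s\in S}\Delta_s$, and $\Delta$ is the sum over all scales.
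\end{defn}

Distinct scales correspond to distinct Archimedean classes, so these sums are direct.

\begin{lem}\label{orthogonal}
\leavevmode
\begin{enumerate}
\item Let $L_1,L_2\subseteq K^*$ be fields containing $k^*$ whose value groups meet in $0$. Then they are linearly disjoint over $k^*$, and the value group of $L_1L_2$ is the sum of their value groups.
\item Let $k\subseteq k'\subseteq k^*$ be a field. Every nonzero element of the ring $k'[K]$ has the form $ct^r(1+\varepsilon)$ with $0\neq c\in k'$, $r\in\RR$ and $v(\varepsilon)>0$.
\item If $c_i\in k^*$ are linearly independent over $k$ and $b_i\in K$, then $v(\sum c_ib_i)=\min v(b_i)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Since $k^*$ represents the residue field, every finite dimensional $k^*$-subspace of $K^*$ has a basis with pairwise distinct values. If $(a_i)$ and $(b_j)$ are such families in $L_1$ and $L_2$, the products $a_ib_j$ again have pairwise distinct values. Both assertions follow.

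(2) In the same way, the element can be written as $\sum c_ib_i$ with $c_i\in k'$ and with $b_i\in K$ of pairwise distinct values. Take the leading term.

(3) Rescale so that the minimum is $0$, and pass to residues.
\end{proof}

\begin{lem}\label{disjoint}
If $m\in\ZZ^*$ is infinite, then $K$ and $\sigma_m(K)$ are linearly disjoint over $\Fbar$.
\end{lem}

\begin{proof}
Applying $\sigma_{-m}$ if necessary, we may take $m>0$. Let $\sigma_m(b_1),\ldots,\sigma_m(b_r)$ be a minimal $K$-linearly dependent family, with $b_i\in K$. It satisfies a unique relation $\sum c_i\sigma_m(b_i)=0$ with $c_i\in K$ and $c_1=1$. Let $E$ be the field generated by the $b_i$ and $c_i$, and let $E_n=E^{p^n}$. The $\sigma_m(b_i)$ lie in the ultrapower $E_n^*$, which is linearly disjoint from $E$ over $E_n$. So they are dependent over $E_n$, and by uniqueness $c_i\in E_n$. This holds for all $n$, and $\bigcap E_n$ is finite because $E$ is finitely generated.
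\end{proof}

\begin{defn}
Let $s\neq0$ be a scale, represented by $m$. We let $K_s$ be the field generated over $k^*$ by all the elements $g(\sigma_my)$, where $y$ is a finite tuple from $\cM$ and $g$ is a power series over $k_1$ in the corresponding number of variables. We put $K_0=k^*K$.
\end{defn}

Here $g(\sigma_my)$ is the class of the sequence $g(y^{q^{m_n}})$, where $(m_n)$ represents $m$. The field $K_s$ does not depend on the choice of $m$, and it contains $\sigma_m(K)$.

\begin{prop}\label{pure}
The value group of $K_s$ is $\Delta_s$.
\end{prop}

\begin{proof}
For $s=0$ use Lemma \ref{orthogonal}(2). Let $m$ be infinite. By concatenating tuples we may work with a single $y$. Let $Z$ be the corresponding tuple of variables, and define
\[
\psi\colon k_1[[Z]]\to K^*,\qquad\psi(g)=\sigma_{-m}\bigl(g(\sigma_my)\bigr).
\]
This ring homomorphism agrees with $\sigma_{-m}$ on constants, and $\psi(h)=h(y)$ for $h\in\Fq[[Z]]$. Moreover $v(\psi(g))\geq\operatorname{ord}(g)\cdot\min v(y_i)$.

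We must show that an element $w=\sum_{j=1}^rc_j\psi(g_j)$ with $c_j\in k^*$ is zero or has real valuation. Truncating the $g_j$ approximates $w$ to any real precision by elements of $k^*[K]$. So by Lemma \ref{orthogonal}(2), either $v(w)$ is real or $w$ is negligible. We assume that $w$ is negligible and prove that $w=0$.

\textbf{Step 1.} We reduce to the case $c_j\in k$. Let $k'$ be the field of fractions of $k[\sigma_{-m}(k_1)]$. Choose $d_l\in k^*$, linearly independent over $k'$, such that the $c_j$ are combinations of the $d_l$ with coefficients in $k[\sigma_{-m}(k_1)]$. Then $w=\sum d_lw_l$, where each $w_l$ is a $k$-linear combination of values of $\psi$.

Each $w_l$ is approximated by elements of $k'[K]$. So it is negligible, or has the form given in Lemma \ref{orthogonal}(2) with $c\in k'$. Leading terms of this form cannot cancel in $\sum d_lw_l$. Hence every $w_l$ is negligible, and we may replace $w$ by $w_l$.

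\textbf{Step 2.} Suppose that $c_j\in k$. Let
\[
M=\Bigl\{(h_j)\in\Fq[[Z]]^r\colon\sum c_jh_j(y)=0\Bigr\}.
\]
Choose a basis $(e_\alpha)$ of $k_1$ over $\Fq$. Write $g_j=\sum_\alpha e_\alpha h_{j\alpha}$, a $Z$-adically convergent sum with $h_{j\alpha}\in\Fq[[Z]]$, and put $b_\alpha=\sum_jc_jh_{j\alpha}(y)\in K$. Then $b_\alpha\to0$, and the partial sums of $\sum\sigma_{-m}(e_\alpha)b_\alpha$ approximate $w$ to any real precision.

The $e_\alpha$ are linearly independent over $\Fbar$, since $k_1\cap\Fbar=\Fq$. By Lemma \ref{disjoint}, the $\sigma_{-m}(e_\alpha)$ are linearly independent over $k$. As $w$ is negligible, Lemma \ref{orthogonal}(3) gives $b_\alpha=0$ for every $\alpha$.

Thus $(g_j)$ lies in the closure of the submodule of $k_1[[Z]]^r$ generated by $M$. Submodules of a finite module over a Noetherian local ring are closed. So $(g_j)=\sum_iu_ih^{(i)}$ is a finite sum with $u_i\in k_1[[Z]]$ and $h^{(i)}\in M$, and
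\[
w=\sum_i\psi(u_i)\sum_jc_jh^{(i)}_j(y)=0.\qedhere
\]
\end{proof}

\section{Formal Groups and the Frobenius}\label{sec:formal}

A semiabelian variety $G$ over $k$ need not descend to a finite field, but its formal group $\widehat G$ does so up to isogeny. In order to use Proposition \ref{pure}, we arrange for the isogeny to be defined over a field $k_1$ as in Section \ref{sec:scales}.

\subsection{Charts}
By a \emph{formal group} we mean a commutative formal Lie group of finite height, or equivalently a connected $p$-divisible group. We use the following consequences of the Dieudonn\'e--Manin classification; see \cite[Chapter IV]{Dem}.

\begin{fact}\label{DM}
Every formal group over $k$ is isogenous to one defined over $\mathbf{F}_p$. Every homomorphism over $k$ between formal groups defined over $\Fbar$ is itself defined over $\Fbar$.
\end{fact}

\begin{defn}
A \emph{chart} of a semiabelian variety $G$ over $k_1$ is a formal group $H$ over $\Fq$ together with an isogeny $\iota\colon H_{k_1}\to\widehat G$ over $k_1$.
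\end{defn}

\begin{prop}\label{charts}
Let $G$ be a semiabelian variety over $k$. One can choose $q$ and $k_1$, with $k_1\cap\Fbar=\Fq$, so that the following hold.
\begin{enumerate}
\item The variety $G$ and all its semiabelian subvarieties are defined over $k_1$.
\item The quotients $G/B$ by semiabelian subvarieties have charts in which the projections $G/B\to G/B'$, for $B\subseteq B'$, are given by homomorphisms over $\Fq$.
\end{enumerate}
\end{prop}

\begin{proof}
By Fact \ref{DM} there are a finite subgroup scheme $D\subseteq\widehat G$, a formal group $H_0$ over $\mathbf{F}_p$, and an isomorphism $j\colon H_{0,k}\to\widehat G/D$. Let $k_0\subseteq k$ be a finitely generated field over which $G$, $D$, a splitting of the maximal torus, and all endomorphisms of the abelian quotient are defined. Put $\Fq=k_0\cap\Fbar$. Choose an automorphism $\tau$ of $k$ over $k_0$ which induces $a\mapsto a^q$ on $\Fbar$, and let $k_1$ be its fixed field. A semiabelian subvariety is determined by its maximal torus and by its image in the abelian quotient. Both are $\tau$-stable, so (1) holds.

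Choose coordinates on $H_0$ over $\mathbf{F}_p$ and on $\widehat G/D$ over $k_0$. The automorphism $u=j^{-1}\circ j^\tau$ of $H_0$ has coefficients in $\Fbar$, by Fact \ref{DM}. We claim that there is a formal change of coordinates $w$ over $\Fbar$ with $u\circ w^\tau=w$. Indeed, the $n$-jets of coordinate changes form a connected algebraic group. By Lang's theorem the equation has a finite nonempty set of solutions in that group, and we pass to the inverse limit.

Now $j\circ w$ is $\tau$-invariant, hence defined over $k_1$. Pulling back the group law along it gives a formal group $H$ with coefficients in $k_1\cap\Fbar=\Fq$. Composing $j\circ w$ with an isogeny $\widehat G/D\to\widehat G$ over $k_0$ gives a chart $\iota$ of $G$.

For a semiabelian subvariety $B$, let $N_B\subseteq H_k$ be the unique $p$-divisible subgroup with $\iota(N_B)=\widehat B$. By Fact \ref{DM} it is the image of a homomorphism defined over $\Fbar$. It is also $\tau$-stable, so it is defined over $\Fq$. The groups $H/N_B$ give the required charts.
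\end{proof}

\subsection{Monomials}
Let $(H,\iota)$ be a chart of $G$, and choose coordinates on $H$ over $\Fq$. For $x\in H(\cM)$, let $v(x)$ be the least valuation of a coordinate. Let $\Phi$ be the Frobenius endomorphism of $H$, which raises coordinates to the power $q$. Then
\[
v(x+x')\geq\min\{v(x),v(x')\},\qquad v(px)\geq2v(x),\qquad v(\Phi x)=qv(x).
\]
Isogenies of formal groups are bijective on $\cM$-points. So $H(\cM)$ is a $\QQ_p$-vector space, and we identify it with $\widehat G(\cM)$ by $\iota$. Note that
\[
G(\cO)=G(k)\oplus\widehat G(\cM).
\]
The endomorphism ring of $H$ is finite over $\ZZ_p$. Hence every finite subset of $\widehat G(\cM)$ lies in a finite dimensional $\QQ_p$-subspace $V$ with $\Phi V=V$. We call such a $V$ a \emph{Frobenius space}.

The \emph{scale} of a point $x\in\widehat G(\cM)^*$ is the scale of $v(x)$, with the scale of $0$ taken to be larger than all others. Since a power of $\Phi$ factors through $\iota$, local coordinates on $G$ give the same scale.

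\begin{defn}
A \emph{monomial} in $V^*$ is a point $\Phi^my$ with $0\neq y\in V$ and $m\in\ZZ^*$.
\end{defn}

The coordinates of $\Phi^my$ on $H$ are $\sigma_my$, and $\iota$ is given by power series over $k_1$. So its scale $s$ is the class of $m$, and
\begin{equation}\label{rational}
\Phi^my\in G(K_s).
\end{equation}

\begin{lem}\label{leading}
Let $V$ be a Frobenius space and $0\neq x\in V^*$. There is a monomial $a$ of the same scale as $x$ such that $x-a$ has larger scale.
\end{lem}

\begin{proof}
For real $\rho>0$ let $V_\rho=\{y\in V\colon v(y)\geq\rho\}$. This $\ZZ_p$-submodule spans $V$ and contains no line, because $v(py)\geq2v(y)$. It is therefore a lattice, hence compact and open in the $p$-adic topology.

Choose $m$ with $1\leq v(\Phi^{-m}x)<q$. A sequence in $V_1$ representing $\Phi^{-m}x$ converges along the ultrafilter to some $y\in V_1$. Then $v(\Phi^{-m}x-y)$ exceeds every real number. In particular $y\neq0$, and we take $a=\Phi^my$.
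\end{proof}

\section{The Separation Theorem}\label{sec:separation}

Let $G$ be a semiabelian variety over $k$, with the data of Proposition \ref{charts}. The quotients of $G$ inherit such data, with the same $q$ and $k_1$. The next theorem says that finitely many prescribed scales can be removed from a point by subtracting monomials.

\begin{thm}\label{separation}
Let $V\subseteq\widehat G(\cM)$ be a Frobenius space, $\Sigma$ a finite set of scales and $s$ a scale. Let $x\in V^*$ have scale at least $s$. Then there is a finite sum $x'$ of monomials, whose scales lie in $\Sigma$ and are at least $s$, such that the value group of $k^*(x-x')$ is contained in $\Delta_S$, where
\[
S=\{s'\colon s'\geq s,\ s'\notin\Sigma\}.
\]
\end{thm}

\textbf{Informal Idea.} We expand $x$ into monomials of increasing scales. They are independent, so the locus of the partial sum keeps growing until it is stable under a nonzero subgroup $B$. From then on the motion of the remainder along $B$ is too small to be detected, and we can work in $G/B$.

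\begin{proof}
We argue by induction on $\dim G$, the case $G=0$ being trivial.

\textbf{Step 1.} Put $x_0=x$. As long as $x_i\neq0$, use Lemma \ref{leading} to write $x_i=a_i+x_{i+1}$, where $a_i$ is a monomial with the same scale $s_i$ as $x_i$. Then $s\leq s_0<s_1<\cdots$, and
\[
x=b_r+c_r+x_r,\qquad b_r=\sum_{i<r,\ s_i\notin\Sigma}a_i,\qquad c_r=\sum_{i<r,\ s_i\in\Sigma}a_i.
\]
Let $S_r=\{s_i\colon i<r\}\setminus\Sigma$. By \eqref{rational}, Proposition \ref{pure} and Lemma \ref{orthogonal}(1), the value group of $k^*(b_r)$ lies in $\Delta_{S_r}$. If some $x_r$ vanishes, we take $x'=c_r$. So assume that the expansion is infinite.

\textbf{Step 2.} Let $W_r$ and $C_r$ be the loci of $b_r$ and $a_r$ over $k^*$. The point $a_r$ is nonzero and reduces to $0$, so the irreducible variety $C_r$ contains $0$ and has positive dimension.

Suppose that $s_r\notin\Sigma$. Then $k^*(b_r)$ and $k^*(a_r)$ are linearly disjoint over $k^*$, by Lemma \ref{orthogonal}(1). So $W_{r+1}$ is the closure of $W_r+C_r$, and it contains $W_r$. There are infinitely many such $r$, and $W_{r+1}=W_r$ for the remaining ones. We may therefore fix $r$ with $s_r\notin\Sigma$ and $W_{r+1}=W_r$.

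The group $B=\Stab(W_r)$ contains $C_r$, so it is nonzero. Being a semiabelian subvariety, it is defined over $k$. Let $\pi\colon G\to G/B$ be the projection.

\textbf{Step 3.} The map $\pi$ commutes with $\Phi$, so $\pi V$ is a Frobenius space. Each of its monomials lifts to a monomial in $V^*$ of the same scale. Apply the induction hypothesis to $\pi x_r$, with $s_r$ in place of $s$, and lift the monomials obtained. This gives a sum $c$ of monomials, with scales in $\Sigma$ and at least $s_r$, such that the value group of $k^*(\pi(x_r-c))$ lies in $\Delta_{S'}$, where
\[
S'=\{s'\colon s'\geq s_r,\ s'\notin\Sigma\}.
\]
We will show that $x'=c_r+c$ works. Note that $x-x'=b_r+(x_r-c)$.

Choose a locally closed subvariety $N\subseteq G$ over $k$ which contains $0$ and is \'etale over $G/B$. Its formal completion at $0$ maps isomorphically to that of $G/B$. Hence we can write
\[
x_r-c=\beta+\nu,\qquad\beta\in B(K^*),\quad\nu\in N(K^*),
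\]
where $\beta$ and $\nu$ are points of $\widehat G(\cM)^*$ of scale at least $s_r$. The field $k^*(\nu)$ is algebraic over $k^*(\pi(x_r-c))$, so its value group also lies in the divisible group $\Delta_{S'}$.

\textbf{Step 4.} We claim that $k^*(b_r+\beta)$ and $k^*(b_r)$ have the same value group. Let $f$ lie in the local ring of $G_{k^*}$ at $0$. If $f(b_r)=0$, then $f$ vanishes on $W_r$. Since $B$ stabilizes $W_r$, we get $f(b_r+\beta)=0$.

Suppose that $f(b_r)\neq0$. In the local ring of $G\times G$ at the origin, the function $f(z+z')-f(z)$ lies in the ideal generated by the local coordinates of $z'$. So $f(b_r+\beta)-f(b_r)$ is zero, or has positive valuation of scale at least $s_r$. This exceeds $v(f(b_r))\in\Delta_{S_r}$. Thus $f(b_r+\beta)$ and $f(b_r)$ have the same valuation, which proves the claim.

Finally, $x-x'=(b_r+\beta)+\nu$ is rational over the compositum of $k^*(b_r+\beta)$ and $k^*(\nu)$. The sets $S_r$ and $S'$ are disjoint subsets of $S$, so Lemma \ref{orthogonal}(1) completes the proof.
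\end{proof}

Degenerating varieties will contribute an extra term from the maximal torus $T=\Gm^d$ of $G$. This is the reason for allowing several scales in $\Sigma$.

\begin{cor}\label{trivially-valued}
Let $V$ be a Frobenius space and let $u_n\in G(k)+V$. Let $\gamma_n\in\RR^d$ tend to $0$ along the ultrafilter. Then there are $y\in V$ and an algebraically closed field $F$ with $k\subseteq F\subseteq\cO_\Omega$ such that
\[
\lim\,(t^{\gamma_n}+u_n)-y\in G(F).
\]
\end{cor}

\begin{proof}
Let $\gamma$ be the class of $(\gamma_n)$. Its coordinates $\gamma^{(1)},\ldots,\gamma^{(d)}$ are infinitesimal. Since $\Delta$ is divisible, we can choose the coordinates on $T$ so that $\gamma^{(i)}\in\Delta$ for $i\leq l$, while the remaining coordinates are $\QQ$-linearly independent modulo $\Delta$. Only negative scales occur in $\gamma^{(1)},\ldots,\gamma^{(l)}$. Let $\Sigma$ consist of these scales together with $0$.

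Write the class of $(u_n)$ as $\zeta+x$ with $\zeta\in G(k^*)$ and $x\in V^*$. Take $x'$ as in Theorem \ref{separation}, and let $y\in V$ be the sum of its monomials of scale $0$. Let $L_0$ be the compositum of $k^*(x-x')$ and the fields $K_s$ for $0\neq s\in\Sigma$. By Lemma \ref{orthogonal}(1), its values lie in $\sum_{s\neq0}\Delta_s$. It contains $t^{\gamma^{(i)}}$ for $i\leq l$, because $t^{rq^m}=\sigma_m(t^r)$.

Let $L$ be obtained from $L_0$ by adjoining the remaining $t^{\gamma^{(i)}}$. By independence, its value group is generated by that of $L_0$ and the $\gamma^{(i)}$. So every value of $L$ is infinitesimal or infinite. The image of $L\cap\Kfin$ in $\Omega$ is therefore a trivially valued field, and we let $F$ be its algebraic closure. The point $t^\gamma+\zeta+x-y$ lies in both $G(L)$ and $G(\Kfin)$, so its image in $G(\Omega)$ lies in $G(F)$.
\end{proof}

\section{Lifting from the Special Fiber}\label{sec:lift}

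We now fix a semiabelian variety $A$ over $K$, and relate its points to those of a semiabelian variety over $k$.

\subsection{Uniformization}

\begin{fact}\label{uniformization}
There is a smooth separated commutative group scheme $\cA$ of finite presentation over $\cO$, with generic fiber $A$ and semiabelian special fiber $G$. If $T=\Gm^d$ is the maximal torus of $G$, there is an analytic homomorphism $e\colon T_K^{\mathrm{an}}\to A^{\mathrm{an}}$ with the following properties.
\begin{enumerate}
\item It restricts to a homomorphism between the formal completions of $T_{\cO}$ and $\cA$ along their special fibers, which reduces to the inclusion $T\subseteq G$.
\item The map $\RR^d\to A(K)/\cA(\cO)$ given by $\gamma\mapsto e(t^\gamma)$ is onto, and its kernel $\Lambda$ is finitely generated. If $A$ is an abelian variety, then $\Lambda$ is cocompact.
\end{enumerate}
\end{fact}

For abelian varieties, the model comes from Gabber's lemma \cite{De} and the valuative criterion of properness, and $e$ comes from Raynaud's uniformization \cite[\S1]{BL}. In general $A$ is an extension of an abelian variety $A_0$ by a torus. The rigidified line bundles defining the extension extend uniquely to the model of $A_0$, which is smooth with irreducible fibers; this gives $\cA$. On an analytic torus, line bundles are trivial and invertible functions are monomials \cite[Chapter 6]{FvP}. So the extension splits after pullback to the uniformizing torus of $A_0$, and a splitting gives $e$.

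\begin{defn}
A sequence $x_n\in A(K)$ is \emph{bounded} if $x_n\in e(t^{\gamma_n})+\cA(\cO)$ for some bounded sequence $\gamma_n\in\RR^d$.
\end{defn}

Every sequence of torsion points is bounded, since $\QQ\Lambda/\Lambda$ has a bounded set of representatives. In an abelian variety every sequence is bounded.

\subsection{The Lifting Map}
The group scheme $\cA$ descends to a subring $k[b_1,\ldots,b_r]$ of $\cO$, where we may take $r\geq1$ and $0\neq b_i\in\cM$. Let $R$ be the image of the homomorphism
\[
k[[Z_1,\ldots,Z_r]]\to\cO,\qquad Z_i\mapsto b_i.
\]
It is a complete Noetherian local domain with residue field $k$ and maximal ideal $\mathfrak n\neq0$. We regard $\cA$ as defined over $R$.

Choose $0\neq\varpi\in\cM$ with $\mathfrak n\subseteq\varpi\cO$. Then $\cA$ and $G$ have the same base change to $\cO/\varpi$. Decreasing $v(\varpi)$, we may also assume that $e$ agrees modulo $\varpi$ with the inclusion of $T$ in $G$.

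Let $S$ be an $R$-algebra which is complete for an ideal $I\supseteq\mathfrak nS$. We use $I=\mathfrak n$ for $S=R$, and $I=\varpi S$ for $\cO$-algebras. Points of $\cA$ over $S$ are understood as compatible systems of points over the $S/I^n$. These are ordinary $S$-points if $S$ is local, or if they lie in an affine open subscheme. Put
\[
P(S)=\{(z_i)_{i\geq0}\colon z_i\in G(S),\ pz_{i+1}=z_i\}.
\]
Given $z\in P(S)$, use smoothness to lift the image of $z_i$ in $G(S/I)=\cA(S/I)$ to a point $\widehat z_i\in\cA(S)$, and define
\[
z^\sharp=\lim_{i\to\infty}p^i\widehat z_i\in\cA(S),
\]
the limit being $I$-adic. The kernel of $\cA(S/I^{2n})\to\cA(S/I^n)$ is killed by $p$. So modulo $I^{2^i}$ the point $p^i\widehat z_i$ is independent of the lift and agrees with all later terms. Thus the limit exists, at a rate independent of $z$. The map $z\mapsto z^\sharp$ is a homomorphism, functorial in $(S,I)$, and $z^\sharp\equiv z_0$ modulo $I$.

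From now on we fix charts for $G$ as in Proposition \ref{charts}.

\begin{lem}\label{into-V}
Let $\Gamma\subseteq\cA(\cO)$ have finite rank. There is a Frobenius space $V$ such that every element of $\Gamma$ equals $z^\sharp$ for some $z\in P(\cO)$ with $z_0\in G(k)+V$.
\end{lem}

\begin{proof}
The construction above, applied to all shifts of a sequence, shows that reduction modulo $\varpi$ is bijective on $\varprojlim_p\cA(\cO)$. The same holds for $G$. This identifies $P(\cO)$ with $\varprojlim_p\cA(\cO)$, and $\sharp$ with the projection to the initial term.

The group $\cA(\cO)$ is $p$-divisible, since $G(k)$ is, and since $p$ is finite and flat on the formal group of $\cA$. So $\sharp$ is onto. Its kernel $M$ is the Tate module of $\cA(\cO)$, a finitely generated $\ZZ_p$-module.

Let $\lambda(z)$ be the component of $z_0$ in $\widehat G(\cM)$. For $z\in M$ we have $z_0\equiv0$ modulo $\varpi$, so $\lambda(p^iM)$ vanishes modulo $\varpi^{2^i}$. Hence $\lambda$ is continuous on $M$, and therefore $\ZZ_p$-linear there. The preimage of $\Gamma$ in $P(\cO)$ has finite rank modulo $M$. So its image under $\lambda$ spans a finite dimensional $\QQ_p$-space, which is contained in a Frobenius space.
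\end{proof}

\begin{prop}\label{limit}
Let $(x_n)$ be a bounded sequence in a finite rank subgroup of $A(K)$. Then $\lim x_n$ exists, and
\[
\lim x_n=a+z^\sharp
\]
for some $a\in A(K)$, some algebraically closed field $F$ with $k\subseteq F\subseteq\cO_\Omega$, and some $z\in P(F)$.
\end{prop}

\begin{proof}
Write $x_n=e(t^{\delta_n})+x'_n$ with $\delta_n$ bounded and $x'_n\in\cA(\cO)$. Since $\Lambda$ is finitely generated, the $\delta_n$ lie in a group of finite rank, and so do the $x'_n$. By Lemma \ref{into-V} we have $x'_n=w_n^\sharp$, where the initial term $u_n$ of $w_n\in P(\cO)$ lies in $G(k)+V$ for a fixed Frobenius space $V$. The termwise limit $w$ of the $w_n$ lies in $P(\cO_\Omega)$. Since the convergence defining $\sharp$ is uniform, $\lim x'_n=w^\sharp$.

Write $\delta_n=\delta+\gamma_n$ with $\gamma_n\to0$ along the ultrafilter. The points $w'_i=\lim t^{\gamma_n/p^i}$ lie in $T(\cO_\Omega)$ and form an element $w'\in P(\cO_\Omega)$. By the choice of $\varpi$, the points $e(w'_i)$ can serve as the lifts in the definition of $(w')^\sharp$. Hence $(w')^\sharp=e(w'_0)=\lim e(t^{\gamma_n})$, and
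\[
\lim x_n=e(t^\delta)+(w'+w)^\sharp.
\]

Take $y$ and $F$ from Corollary \ref{trivially-valued}. Put $\widetilde y=(p^{-i}y)_i\in P(\cO)$ and $z=w'+w-\widetilde y$. Then $z_0\in G(F)$. Since multiplication by $p$ is finite on $G$ and $F$ is algebraically closed, all the $z_i$ lie in $G(F)$. We conclude with $a=e(t^\delta)+\widetilde y^{\,\sharp}$.
\end{proof}

\begin{prop}\label{dense}
Let $k\subseteq F\subseteq\cO_\Omega$ be a field and let $z\in P(F)$. Then the locus of $z^\sharp$ over $K$ is the Zariski closure of a subset of $\bigcap_ip^i\cA(R)$.
\end{prop}

\begin{proof}
Choose an affine open $U\subseteq\cA$ whose special fiber $U_k$ contains $z_0$. The preimage of $U_k$ under $p^i$ is affine and finite over $U_k$. Let $D\subseteq F$ be the union over $i$ of the images of its coordinate ring under evaluation at $z_i$. Then $z\in P(D)$, and $D$ is a domain which is integral over a finitely generated $k$-algebra. In particular, every nonzero element of $D$ has nonzero image under some $k$-homomorphism $\xi\colon D\to k$.

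Let $S$ be the $\varpi$-adic completion of $\cO\otimes_kD$. If $(d_\alpha)$ is a $k$-basis of $D$, the elements of $S$ are the sums $\sum c_\alpha d_\alpha$ with $c_\alpha\to0$ in $\cO$. There is a natural map $S\to\cO_\Omega$, and every $\xi$ extends to a map $S\to\cO$.

A nonzero element of $S$ is a scalar multiple of one with nonzero image in $S/\cM S=D$. Since $F$ is trivially valued, it follows that $S\to\cO_\Omega$ is injective. It also follows that no nonzero element of $S$ is killed by all the $\xi$.

By functoriality, $z^\sharp$ comes from a point of $U(S)$ whose image under $\xi$ is $(\xi z)^\sharp$. So a regular function on $U_K$ vanishes at $z^\sharp$ if and only if it vanishes at all the $(\xi z)^\sharp$. Finally, $\xi z$ lies in the $p$-divisible group $P(k)$, which $\sharp$ maps into $\cA(R)$.
\end{proof}

\section{Limits of Torsion Points}\label{sec:proof}

\subsection{The Locus of a Limit}
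We use Hrushovski's theorem in the following form.

\begin{fact}[{\cite[\S6]{Hr}}]\label{hrushovski}
Let $L$ be a separably closed field with $1<[L:L^p]<\infty$, and let $k=\bigcap_nL^{p^n}$. Let $A$ be a semiabelian variety over $L$, and $Y$ an irreducible closed subvariety of $A_{L^{\mathrm{alg}}}$ with $\Stab(Y)=0$. Suppose that $Y\cap\bigcap_np^nA(L)$ is Zariski dense in $Y$. Then there are a semiabelian variety $A_1$ over $k$ and a homomorphism $h\colon A_1\to A$ over $L^{\mathrm{alg}}$ such that $Y$ lies in a translate of $h(A_1)$.
\end{fact}

\begin{rem}
The main theorem of \cite{Hr} is phrased for subgroups of prime-to-$p$ division hulls of finitely generated groups. Its proof begins by replacing the group with a coset of $\bigcap p^nA(L')$, for $L'$ a saturated elementary extension of $L$. The rest of that proof uses only the density of this coset in $Y$, and establishes Fact \ref{hrushovski}. See also \cite{BBP} for the semiabelian case.
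\end{rem}

\begin{thm}\label{locus}
Let $A$ be a semiabelian variety over $K$ and $(x_n)$ a bounded sequence in a finite rank subgroup of $A(K)$. Let $Y$ be the locus of $\lim x_n$ over $K$. If $\Stab(Y)=0$, then there are a semiabelian variety $A_1$ over $k$ and a homomorphism $h\colon A_1\to A$ over $K$ such that $Y$ lies in a translate of $h(A_1)$.
\end{thm}

\begin{proof}
Let $R$ be as in Section \ref{sec:lift}, let $E$ be its field of fractions, and let $L$ be the separable closure of $E$ in $K$. By Propositions \ref{limit} and \ref{dense}, the points of $\bigcap p^nA(L)$ are dense in a translate of $Y$. It remains to check that $L$ satisfies the hypotheses of Fact \ref{hrushovski} with our field $k$.

The ring $R$ is finite over $R^p$, so $[L:L^p]$ is finite. The normalization $R'$ of $R$ is a Noetherian local domain with residue field $k$. A nonzero element $a$ of the field $\bigcap E^{p^n}$ has order zero at every height one prime of $R'$, so it is a unit of $R'$. If $c\in k$ is its residue, then $a-c$ lies in the same field and is not a unit, whence $a=c$. Thus $\bigcap E^{p^n}=k$.

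An element of $\bigcap L^{p^n}$ has a minimal polynomial over $E$ with coefficients in $\bigcap(E\cap L^{p^n})=\bigcap E^{p^n}$. So $\bigcap L^{p^n}=k$. As $L\neq k$, the field $L$ is not perfect.
\end{proof}

\subsection{Proof of the Main Theorems}

\begin{thm}\label{exact}
Let $(x_n)$ be a sequence of torsion points of a semiabelian variety $A$ over $K$, and let $Y$ be the locus of $\lim x_n$ over $K$. Then $x_n\in Y$ for almost all $n$.
\end{thm}

\begin{proof}
We argue by induction on $\dim A$.

\textbf{Step 1.} Suppose that $B=\Stab(Y)$ is nonzero, and let $\pi\colon A\to A/B$ be the projection. Then $\pi(Y)$ is closed and is the locus of $\lim\pi x_n$. By induction $\pi x_n\in\pi(Y)$ for almost all $n$, and we conclude because $Y=\pi^{-1}\pi(Y)$.

\textbf{Step 2.} Suppose now that $\Stab(Y)=0$. Take $h\colon A_1\to A$ as in Theorem \ref{locus}, and put $A'=h(A_1)$. The image of $\lim x_n$ in $A/A'$ is $K$-rational, so the images of the $x_n$ converge along the ultrafilter.

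The group $(A/A')(K)$ has a torsion free open subgroup. Indeed, a small ball about $0$ is a group with no torsion of order prime to $p$, and we can shrink it to exclude the finitely many points of order $p$. So almost all the $x_n$ have the same image in $A/A'$. Translating the sequence by one of its terms, we may assume that they lie in $A'$.

\textbf{Step 3.} Every torsion point of $A'$ is the image of a torsion point of $A_1$, and these are $k$-rational. So we can write $x_n=h(w_n)$ with $w_n\in A_1(k)$, for almost all $n$. Let $w\in A_1(k^*)$ be the class of $(w_n)$, and let $U\subseteq A_1$ be an affine open over $k$ containing it.

Let $f$ be one of finitely many equations of $h^{-1}(Y)$ in $U_K$. Since $h(\lim w_n)\in Y$, the element $f(w)$ is negligible. But it lies in $k^*[K]$, so it is zero by Lemma \ref{orthogonal}(2). Thus $f(w_n)=0$ for almost all $n$, as required.
\end{proof}

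\begin{proof}[Proof of Theorem \ref{main}]
We may enlarge $K$ so that our conventions hold. If the theorem fails, there are torsion points $x_n\notin X$ with $d(x_n,X)\to0$. The point $\lim x_n\in A(\Omega)$ satisfies the equations of the projective closure of $X$, so it lies on $X$. Hence its locus is contained in $X$. By Theorem \ref{exact}, almost all the $x_n$ lie on $X$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite-rank}]
(1) Enlarge $K$ so that our conventions hold, without changing $k$. The hypothesis on $A$ is preserved. Let $Y\subseteq X$ be the locus of $\lim x_n$, and put $B=\Stab(Y)$. The quotient $A/B$ is isogenous to a subvariety of $A$, so it receives no nonzero homomorphism from a semiabelian variety over $k$. Theorem \ref{locus}, applied in $A/B$, shows that $Y/B$ is a point.

Thus $Y$ is a coset of $B$, and the images of the $x_n$ converge to $Y/B$ along the ultrafilter, hence along a subsequence. The subvariety $B$ is defined over the original field. So is the point $Y/B$, since that field is complete.

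(2) Given a sequence in the intersection, choose $x_n\in\Gamma$ within distance $1/n$ of its $n$-th term. In (1) we must have $B=0$, so a subsequence converges. The intersection is closed, hence compact.
\end{proof}

\end{document}
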